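\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\bA}{\bar A}
\newcommand{\bd}{\bar\delta}
\newcommand{\bp}{\bar p}
\newcommand{\bV}{\bar V}
\newcommand{\one}{\mathbf{1}}

\newtheorem{hypo}{Hypothesis}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defReg}{Definition (Regular Solution)}
\newtheorem*{defBounce}{Definition (Bounce)}

\begin{document}

\title{Mixmaster Universes without Particle Horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Misner introduced the Mixmaster universe in 1969 as a cosmology that might have no particle horizons. Brehm proved that horizons do form in Lebesgue almost every vacuum solution of Bianchi type VIII or IX. He left open whether any solution without rotational symmetry escapes this conclusion, and conjectured that the solutions which escape it are generic in the sense of Baire. We prove the conjecture. For a dense $G_\delta$ set of initial data, light covers an infinite comoving distance along each of the three principal axes, and any two events have a common past. The proof combines invariant cones with a Wa\.zewski argument. We also construct a vacuum solution of type VIII without rotational symmetry that does not converge to the Mixmaster attractor.
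\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(n_1,n_2,n_3)$ be $(1,1,1)$ (Bianchi type IX) or $(1,-1,1)$ (type VIII). Let $\CG$ be the simply connected Lie group with a left invariant frame $e_1,e_2,e_3$ such that $[e_j,e_k]=n_ie_i$ for cyclic $(i,j,k)$, and let $e^1,e^2,e^3$ be the dual frame. From now on $(i,j,k)$ stands for any permutation of $(1,2,3)$. The metric
\begin{equation}\label{metric}
-e^{-\sigma}d\tau^2+\sum_i e^{-y_i(\tau)}\,e^i\otimes e^i ,\qquad \sigma:=y_1+y_2+y_3 ,
\end{equation}
solves the vacuum Einstein equations when
\begin{equation}\label{sys}
y_i'=v_i ,\qquad v_i'=A_i^2-(A_j-A_k)^2 ,\qquad Q(v)=V(y) .
\end{equation}
Here ${}'=\frac{d}{d\tau}$, $A_i:=n_ie^{-y_i}$, and
\[
Q(v):=\sum_{i<j}v_iv_j ,\qquad V(y):=\sum_iA_i^2-2\sum_{i<j}A_iA_j ;
\]
see \cite[Proposition 2.1]{RT}. We write
\[
h_i:=y_j+y_k ,\qquad p_i:=h_i'=v_j+v_k ,\qquad s:=\sigma' .
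\]
The phase space is the $5$-manifold $\CP:=\{(y,v):Q=V,\ s>0\}$. Solutions starting in $\CP$ remain there for all $\tau\ge0$, and the big bang is at $\tau=+\infty$. The system has the scaling symmetry $(y_i,v_i,\tau)\mapsto(y_i+c,e^{-c}v_i,e^c\tau)$. The quotient of $\CP$ by this symmetry, with coordinates $v_i/s$ and $\bA_i:=A_i/s$, is the phase space of Wainwright and Hsu \cite{WH}.

Between the big bang and the time $\tau=0$, a light signal moving along $e_i$ covers the comoving distance
\begin{equation}\label{Ii}
I_i:=\int_0^\infty e^{-h_i/2}\,d\tau .
\end{equation}
If $I_1,I_2,I_3$ are finite, then distinct comoving observers have disjoint pasts at early times, and one says that particle horizons form. Misner \cite{Mi} proposed that the oscillations of type IX remove the horizon in every direction. The estimates in \cite{DLN,Ch} indicated that this is improbable, and the opposite behavior became part of the picture of Belinskii, Khalatnikov, and Lifshitz \cite{BKL}. The survey \cite{HU} separates what was proved from what was believed as of 2009.

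The rigorous theory is organized around the Mixmaster attractor, the set on which $\bA_1\bA_2=\bA_2\bA_3=\bA_3\bA_1=0$. It consists of the Kasner circle of equilibria and of heteroclinic orbits between them. Ringstr\"om \cite{Ri} proved that a type IX vacuum solution converges to this set unless it is a Taub--NUT solution, that is, unless it has the rotational symmetry $A_j\equiv A_k$ for some $j\neq k$. Solutions that follow prescribed heteroclinic chains were constructed by B\'eguin \cite{Be}, by Liebscher, H\"arterich, Webster, and Georgi \cite{LHWG}, and by Reiterer and Trubowitz \cite{RT}; all of these have horizons. B\'eguin and Dutilleul \cite{BD} showed that the solutions following chains have positive measure. The work closest to ours is that of Brehm \cite{Br}. He proved that Lebesgue almost every vacuum solution of type VIII or IX converges to the attractor and forms particle horizons. In \cite[Section 1]{Br} he recorded three open questions.
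\begin{enumerate}
\item Is there a solution, other than the Taub--NUT solutions, that fails to form particle horizons?
\item Do horizons form for initial data that are generic in the sense of Baire? He conjectured that they fail to form on a comeagre set.
\item His attractor theorem for type VIII allows an exceptional class of solutions that are not Taub--NUT. Does this class occur?
\end{enumerate}
We know of no later work that decides any of these questions. In this paper we answer all three.

\subsection{Main Results}

Our principal result proves Brehm's conjecture, for the three directions at once.

\begin{thm}\label{thm1}
In type VIII and in type IX, the initial data for which
\[
I_1=I_2=I_3=\infty
\]
form a dense $G_\delta$ subset of $\CP$.
\end{thm}

The integrals $I_i$ are scale invariant, so the same statement holds in the Wainwright--Hsu phase space. The Taub--NUT data are nowhere dense, so the theorem also answers the first question. We show in Section \ref{App} that any two events of such a spacetime have a common past, and that in type IX the past causal boundary is a single point. Thus the behavior that Misner asked for occurs arbitrarily close to every solution, although by Brehm's theorem it has probability zero.

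The second result shows that Ringstr\"om's theorem, as it stands, does not extend to type VIII. In particular Brehm's exceptional class is not empty.

\begin{thm}\label{thm2}
There is a type VIII solution of \eqref{sys}, which is not Taub--NUT, such that as $\tau\to\infty$,
\[
\bA_1/\bA_2\to-1 ,\qquad \bA_1\bA_2\bA_3\to0 ,\qquad \limsup|\bA_1\bA_2|>0 .
\]
\end{thm}

\subsection{The Loss of Hyperbolicity at the Taub Points}

A large contribution to $I_i$ arises when a solution passes extremely close to one of the three flat Kasner solutions, the Taub points. This mechanism is Misner's. The Kasner circle is not normally hyperbolic at these points, and the constructions cited above impose arithmetic conditions that keep solutions away from them. We have to do the opposite: by an arbitrarily small change of the initial data, we must aim a solution at a Taub point. The accuracy required is far finer than the errors made by the usual discrete approximation at earlier times. Moreover, there is no uniform expansion rate along the solution being perturbed.

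We handle both difficulties with the method that Yang \cite{Ya} used for weakly hyperbolic invariant manifolds, which goes back to Conley \cite{Co}, McGehee \cite{Mc}, and Jones \cite{Jo}. The method separates existence from estimates. Orbits with prescribed behavior exist because a ball does not retract onto its boundary (the Wa\.zewski principle), and invariant cones control how they depend on the prescription. We use a discrete version in which the cones widen with time and no expansion is assumed. It shows that small perturbations of the data fill a disk of polynomial size at any late time. The intermediate value theorem then gives an exact hit.

\subsection{Organization}

Theorem \ref{thm1} is proved in Section \ref{Proof1} and Theorem \ref{thm2} in Section \ref{Proof2}. Section \ref{App} draws the consequences for the causal structure. Appendix \ref{appendix} contains a volume estimate that supplies the solutions to be perturbed.

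\section{Proof of Theorem \ref{thm1}}\label{Proof1}

\subsection{Regular Solutions}

The following identities are immediate from \eqref{sys}:
\begin{gather}
p_i'=-2A_i^2+2A_i(A_j+A_k) ,\qquad s'=-V ,\qquad |A_jA_k|=e^{-h_i} ,\label{id1}\\
p_jp_k=V+v_i^2 ,\qquad p_i\big(s-\tfrac34p_i\big)=V+\tfrac14(v_j-v_k)^2 .\label{id2}
\end{gather}
We also have
\begin{equation}\label{Vbounds}
-3e^{-2\sigma/3}\le V\le\tfrac13s^2 .
\end{equation}
The upper bound holds because $Q=\frac12(s^2-|v|^2)$. For the lower bound put $t_i=|A_i|^{2/3}$. Schur's inequality gives $\sum t_i^3+3t_1t_2t_3\ge\sum_{i\ne j}t_i^2t_j\ge2\sum_{i<j}(t_it_j)^{3/2}$.

The next lemma is standard; compare \cite[Section 1]{RT}.

\begin{lem}\label{lem:basic}
A solution starting in $\CP$ exists and stays in $\CP$ for all $\tau\ge0$. Along it, $\sigma$ increases to $\infty$, $v$ is bounded, and $W:=\frac13s^2+3e^{-2\sigma/3}$ is nonincreasing. Moreover, $p_i\ge-\sqrt6\,e^{-\sigma/3}$ everywhere on $\CP$.
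\end{lem}

\begin{proof}
From $s'\ge-s^2/3$ we get $s\ge(1/s(0)+\tau/3)^{-1}$. Next, $W'=-\frac23s(V+3e^{-2\sigma/3})\le0$. Finally, $|v|^2=s^2-2V\le s^2+6e^{-2\sigma/3}\le3W$, and $p_i=s-v_i$.
\end{proof}

\begin{defReg}
A solution is regular if, for all large $\tau$,
\begin{equation}\label{regular}
h_i\ge\sigma^{3/4}\quad\text{and}\quad p_i\ge\sigma^{-6}\qquad(i=1,2,3) .
\end{equation}
\end{defReg}

\begin{prop}\label{prop:dense}
The initial data of regular solutions are dense in $\CP$.
\end{prop}

The proof is given in Appendix \ref{appendix}.

\begin{defBounce}
A bounce in direction $i$ is a point of $\CP$ at which $v_i=0$ and $y_i<\min(y_j,y_k)$.
\end{defBounce}

\begin{lem}\label{lem:late}
A regular solution has bounces at arbitrarily late times.
\end{lem}

\begin{proof}
By \eqref{regular}, at each late time at least two of the $|A_l|$ are at most $\exp(-\sigma^{3/4}/2)$. Suppose that $v_i=0$ and $v_i'\ge0$ at a late time. Then $V\ge\sigma^{-12}$ by \eqref{id2}, so $A_l^2\ge\sigma^{-12}/2$ for exactly one $l$. The sign of $v_i'$ forces $l=i$, and the point is a bounce.

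If there are no arbitrarily late times of this kind, then each $v_i$ eventually has a fixed sign. If $v_i<0$, then $|A_i|$ increases, and \eqref{id1} drives $p_i$ below zero, contrary to \eqref{regular}. So all $v_i$ are positive. The two largest are at least $\sigma^{-6}/2$, whence $V=Q\ge\sigma^{-12}/4$. By continuity there is one fixed $l$ with $A_l^2\ge\sigma^{-12}/8$ at all late times. Then $v_l'>0$, so $y_l$ grows at least linearly in $\tau$. This is impossible because $y_l\le O(\log\sigma)$ and $\sigma=O(\tau)$.
\end{proof}

\subsection{The Passage from Bounce to Bounce}

From now on $N$ is a large parameter. The letters $C$ and $c$ denote positive constants that do not depend on $N$ and may change from line to line. A quantity is \emph{negligible} if it is $O(\exp(-cN^{2/3}))$. Multiplication by a fixed power of $N$ preserves this property.

To each \emph{label} $(i,j,k)$ we attach coordinates $(X,\varphi)$, where $X=(a,b,\alpha,\beta)$ and $a,b>0$. They are fitted to the explicit solutions of type II; similar variables are used in \cite[Section 3]{RT}. With $\tilde V:=V-A_i^2$ and $\kappa:=(1+\tilde V/(ab)^2)^{1/2}$, put
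\begin{equation}\label{chart}
\begin{gathered}
y_i=\log\frac{\cosh\varphi}{ab} ,\qquad h_k=\frac{\alpha+b\varphi}{a} ,\qquad h_j=\frac{\beta+a\varphi}{b} ,\\
v_i=ab\tanh\varphi ,\qquad p_j=\kappa a^2 ,\qquad p_k=\kappa b^2 .
\end{gathered}
\end{equation}
The first line determines $y$, hence $\kappa$, and then the second determines $v$. The constraint holds because $Q=p_jp_k-v_i^2$. Wherever $p_j,p_k>0$, the inverse is given by $\omega:=(v_i^2+A_i^2)^{1/2}$ and
\begin{equation}\label{inverse}
\begin{gathered}
ab=\omega ,\qquad a/b=(p_j/p_k)^{1/2} ,\qquad \varphi=-y_i-\log(\omega-v_i) ,\\
\alpha=ah_k-b\varphi ,\qquad \beta=bh_j-a\varphi .
\end{gathered}
\end{equation}
A bounce in direction $i$ has $\varphi=0$, and we identify it with its label and its coordinate $X$. With $f:=(A_j-A_k)^2$, the system \eqref{sys} becomes
\begin{equation}\label{field}
\begin{gathered}
\varphi'=\omega-\frac f\omega ,\qquad \omega'=-f\tanh\varphi ,\qquad
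\Big(\log\frac ab\Big)'=\frac{\partial_{y_j}\tilde V}{2p_j}-\frac{\partial_{y_k}\tilde V}{2p_k} ,\\
\alpha'=a'h_k-b'\varphi+ab^2(\kappa-1)+f/a ,\\
\beta'=b'h_j-a'\varphi+a^2b(\kappa-1)+f/b .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:flow}
For every $C_0$ there is a $C$ such that the following holds for large $N$ and all $Y\ge N^{1/2}$. Let $N^{-C_0}\le a,b\le N^{C_0}$, $|\alpha|,|\beta|\le N^{C_0}$, and $[\varphi_0,\varphi_1]\subset[-N^{C_0},N^{C_0}]$. Suppose that $y_j,y_k\ge Y$ at $(X,\varphi)$ for all $\varphi\in[\varphi_0,\varphi_1]$. Then $\varphi$ increases from $\varphi_0$ to $\varphi_1$ along the solution through $(X,\varphi_0)$, and its remaining coordinates $X(\varphi)$ satisfy
\[
|X(\varphi)-X|+\Big|\frac{dX(\varphi)}{d\varphi}\Big|+\Big\|\frac{\partial X(\varphi)}{\partial X}-\mathrm{Id}\Big\|\le N^Ce^{-Y} .
\]
\end{lem}

\begin{proof}
By \eqref{chart}, $\partial y/\partial X$ is bounded by a power of $N$. Hence $y_j,y_k\ge Y-1$ on the product of $[\varphi_0,\varphi_1]$ with a ball of radius $N^{-C}$ about $X$. Every term of $\tilde V$ and of $f$ contains $A_j$ or $A_k$, and $|A_i|\le ab$. So $\tilde V$, $f$, and their first two $y$-derivatives are $O(N^Ce^{-Y})$ on this set. By \eqref{field}, $\varphi'\ge\omega/2$ there, and the vector field $X'/\varphi'$ and its $X$-derivative are $O(N^Ce^{-Y})$. Integration and Gronwall's inequality finish the proof.
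\end{proof}

Write $X=(w,\theta)$ with column vectors $w=(a,b)^T$ and $\theta=(\alpha,\beta)^T$, and let
\[
M_+:=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad M_-:=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
For $a>b$ put $\ell:=\log(4ab^2(a-b))$, and define a model map by
\begin{equation}\label{model}
F^0(w,\theta):=\big(M_+^{-1}w,\ M_+^T\theta+\Lambda(w)\big) ,\quad
\Lambda(w):=\begin{pmatrix}b\ell\\(a-b)\ell+2b\log(2ab)\end{pmatrix}.
\end{equation}
In this case the \emph{new label} is $(j,i,k)$. For $a<b$ we exchange the roles of $(j,a,\alpha)$ and $(k,b,\beta)$. Then $M_-$ replaces $M_+$ and the new label is $(k,j,i)$. On $w$, the model map is the subtractive Euclidean algorithm, which is the Kasner map of \cite{BKL}. Finally, let
\[
\CO(N,C_0):=\Big\{X:\ N^{-C_0}<a,b,|a-b|<N^{C_0},\quad \tfrac12N^{3/4}<\frac\alpha a,\frac\beta b<N^{C_0}\Big\}.
\]

\begin{lem}\label{lem:step}
Fix $C_0$ and let $N$ be large. The solution starting at $(X,0)$ with $X\in\CO(N,C_0)$ later reaches a bounce whose coordinate, with the new label, is $F(X)=(\hat a,\hat b,\hat\alpha,\hat\beta)$. The map $F$ is $C^1$, and $F-F^0$ is negligible together with its derivative. Furthermore,
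\begin{equation}\label{growth}
\frac{\hat\alpha}{\hat a}>\frac\alpha a ,\qquad \frac{\hat\beta}{\hat b}>\frac\beta b ,\qquad
\frac{\hat\alpha}{\hat a}+\frac{\hat\beta}{\hat b}>\frac\alpha a+\frac\beta b+\tfrac14N^{3/4} ,
\end{equation}
and each component of $\hat\theta$ is $1+o(1)$ times that of $M_\pm^T\theta$, uniformly as $N\to\infty$.
\end{lem}

\begin{proof}
By symmetry we may assume $a>b$. We write $\approx$ for equality up to a function of $X$ that is negligible together with its derivative. Let $\Phi:=N^{2/3}$.

For $0\le\varphi\le\Phi$ we have $y_i\le\Phi+O(\log N)$ at $(X,\varphi)$, so $y_j,y_k\ge N^{3/4}/4$. Lemma \ref{lem:flow} carries the solution to $\varphi=\Phi$. At that point
\begin{gather*}
p_j\approx a^2 ,\quad p_k\approx b^2 ,\quad v_i\approx ab ,\quad v_j\approx-b(a-b) ,\quad p_i\approx(a-b)^2 ,\quad A_j\approx0 ,\\
y_i\approx\Phi-\log(2ab) ,\qquad h_k\approx\frac{\alpha+b\Phi}a ,\qquad y_j\approx\frac{\alpha-(a-b)\Phi}a+\log(2ab) ,\\
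h_i=h_j+h_k-2y_i\approx\frac\alpha a+\frac\beta b+\frac{(a-b)^2}{ab}\Phi+2\log(2ab) .
\end{gather*}

We now pass to the coordinates $(\tilde X,\tilde\varphi)$ with label $(j,i,k)$. Regard the corresponding formulas \eqref{inverse} as functions of $y$, $v$, and $A_j$. Their first and second derivatives are bounded by powers of $N$, because $-v_j$, $p_i$, and $p_k$ are at least $N^{-C}$. Therefore
\begin{gather*}
\tilde a\approx a-b ,\qquad \tilde b\approx b ,\qquad \tilde\varphi\approx-\frac{\alpha-(a-b)\Phi}a-\ell<0 ,\\
\tilde\alpha=\tilde ah_k-\tilde b\tilde\varphi\approx\alpha+b\ell ,\\
\tilde\beta=\tilde bh_i-\tilde a\tilde\varphi\approx\alpha+\beta+(a-b)\ell+2b\log(2ab) .
\end{gather*}
The terms containing $\Phi$ have cancelled, and $\tilde X\approx F^0(X)$.

At $(\tilde X,\tilde\varphi)$ we have $y_i,y_k\ge\Phi/2$. If $\varphi$ increases from $\tilde\varphi$ to $0$ with $\tilde X$ held fixed, then $y_j$ decreases while $h_i$ and $h_k$ increase, so $y_i$ and $y_k$ increase. Hence Lemma \ref{lem:flow} applies with $Y=\Phi/2$. It carries the solution to $\varphi=0$ with coordinate $F(X)\approx\tilde X$. There $y_j=O(\log N)$, so the point is a bounce.

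Finally, \eqref{model} gives
\[
\frac{\hat\alpha}{\hat a}\approx\frac\alpha a+\frac b{a-b}\Big(\frac\alpha a+\ell\Big) ,\qquad
\frac{\hat\beta}{\hat b}\approx\frac\beta b+\frac\alpha a+\frac{a-b}b\Big(\frac\alpha a+\ell\Big)+2\log(2ab) .
\]
Since $\ell$ and $\log(2ab)$ are $O(\log N)$, this proves \eqref{growth}. The last assertion holds because $|\Lambda(w)|=O(a\log N)=o(\alpha)$.
\end{proof}

We apply this to a regular solution. We measure $X$ by the norm $\max(|w|,|\theta|)$.

\begin{lem}\label{lem:orbit}
Let $X_0$ be a sufficiently late bounce of a regular solution. Then the solution passes through bounces $X_n=(w_n,\theta_n)$, $n\ge0$, at which $\sigma=\sigma_n$, with the following properties.
\begin{enumerate}
\item The closed ball of radius $\sigma_n^{-4}$ about $X_n$ lies in $\CO(\sigma_n,4)$, and $X_{n+1}=F(X_n)$, where $F$ is taken with $N=\sigma_n$.
\item $\sigma_n+1\le\sigma_{n+1}\le\sigma_n^C$, $\min(a_n,b_n)\ge\frac12\sigma_n^{-3}$, and $w_n$ is bounded.
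\item Let $M_n\in\{M_+,M_-\}$ be the matrix used at $X_n$, and let $G_n:=M_0\cdots M_{n-1}$. Then $\|G_n\|=\|G_n^{-1}\|\le\sigma_n^4$.
\end{enumerate}
\end{lem}

\begin{proof}
Along the solution $v$ is bounded, and so is $\sum A_l^2\le V+2\sum e^{-h_l}$. Consider a late bounce in direction $i$, with $\sigma=N$. By \eqref{regular}, $y_j,y_k\ge N^{3/4}/2$, so $\tilde V$ is negligible. As $(ab)^2=p_jp_k-\tilde V\ge N^{-12}/2$, the number $\kappa-1$ is negligible too. Thus $a$ and $b$ are bounded and at least $N^{-3}/2$. Also $\alpha/a=h_k$ and $\beta/b=h_j$ lie in $[N^{3/4},N]$.

Suppose that $|a-b|\le N^{-3}/10$. Then $a/b$ and $b/a$ are at most $2$. Lemma \ref{lem:flow} carries the solution to $\varphi=N^{2/3}$, where $\sigma\le2N$ and $p_i-(a-b)^2$ is negligible. So $p_i<(2N)^{-6}$, contrary to \eqref{regular}. Hence $|a-b|>N^{-3}/10$, and the ball of radius $N^{-4}$ lies in $\CO(N,4)$.

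Now (1) and (2) follow by induction from Lemma \ref{lem:step}, since $\sigma=\alpha/a+\beta/b+\log(ab)$ at a bounce. For (3), note that $M_nw_{n+1}\le(1+\sigma_n^{-2})w_n$ componentwise. The matrices are nonnegative, so $G_nw_n\le2w_0$, and the entries of $G_n$ are $O(\sigma_n^3)$. A $2\times2$ matrix of determinant one has the same norm as its inverse.
\end{proof}

\subsection{Widening Cones and the Wa\.zewski Argument}

We first work in an abstract setting. Points of $\RR^2\times\RR^2$ are written $x=(q,z)$, with norm $\max(|q|,|z|)$. Let $L_n,\epsilon_n\ge0$ and $r_n>0$ for $n\ge0$, and put
\[
\lambda_n:=1+\sum_{m<n}(L_m+1) ,\qquad U_n:=\{|q|\le r_n,\ |z|\le\lambda_nr_n\} .
\]

\begin{hypo}\label{hypo:T}
The maps $T_n:U_n\to\RR^2\times\RR^2$ have the form
\[
T_n(q,z)=(q,\,z+S_n(q))+E_n(q,z) ,
\]
where $S_n$ and $E_n$ vanish at the origin and have Lipschitz constants $L_n$ and $\epsilon_n$.
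\end{hypo}

\begin{hypo}\label{hypo:rates}
$\sum_n\epsilon_n\lambda_n\lambda_{n+1}\le\frac12$, and $r_{n+1}<(1-\epsilon_n\lambda_n)r_n$ for all $n$.
\end{hypo}

\begin{prop}\label{prop:Wa}
Assume Hypotheses \ref{hypo:T} and \ref{hypo:rates}. For every $n$ and every $q$ with $|q|<r_n$, there is exactly one orbit $x_{m+1}=T_m(x_m)$ such that $x_m\in U_m$ for $0\le m\le n$, $z_0=0$, and $q_n=q$. The map $q\mapsto q_0$ fixes the origin and has Lipschitz constant $2$.
\end{prop}

\begin{proof}
Extend $S_n$ and $E_n$ to the whole space by composing them with the nearest point projections onto the two factors of $U_n$. The Lipschitz constants are unchanged, and $|E_n|\le\epsilon_n\lambda_nr_n$. All orbits are now defined for all times.

\emph{Invariance of the cones.} Let $(\delta q_m,\delta z_m)$ be the difference of two orbits, and suppose that $|\delta z_m|\le\lambda_m|\delta q_m|$. Then
\[
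|\delta q_{m+1}|\ge(1-\epsilon_m\lambda_m)|\delta q_m| ,\qquad
|\delta z_{m+1}|\le(\lambda_m+L_m+\epsilon_m\lambda_m)|\delta q_m| .
\]
By Hypothesis \ref{hypo:rates},
\[
\lambda_{m+1}(1-\epsilon_m\lambda_m)\ge\lambda_m+L_m+\tfrac12\ge\lambda_m+L_m+\epsilon_m\lambda_m ,
\]
so $|\delta z_{m+1}|\le\lambda_{m+1}|\delta q_{m+1}|$. Moreover $\prod(1-\epsilon_m\lambda_m)\ge\frac12$. Consequently any two orbits with $z_0=0$ satisfy
\begin{equation}\label{cone}
|\delta z_m|\le\lambda_m|\delta q_m| ,\qquad |\delta q_m|\ge\tfrac12|\delta q_0|\qquad(m\ge0) .
\end{equation}
This proves uniqueness and the Lipschitz bound.

\emph{Existence.} Take the orbit of $(q_0,0)$ with $|q_0|\le r_0$. Interpolate $q_m$ and $r_m$ linearly to functions $q(t)$ and $r(t)$ on $[0,n]$. Since $|q_{m+1}-q_m|\le\epsilon_m\lambda_mr_m<r_m-r_{m+1}$, the function $|q(t)|-r(t)$ is strictly increasing. Hence the exit time
\[
t_*(q_0):=\max\{t\in[0,n]:|q(t)|\le r(t)\}
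\]
is continuous in $q_0$. The continuous map $q_0\mapsto q(t_*)/r(t_*)$ sends the ball $|q_0|\le r_0$ into the closed unit ball, and equals $q_0/r_0$ on the boundary. If it missed an interior point, we would obtain a retraction of a ball onto its boundary. So it takes the value $q/r_n$. This value has norm less than $1$, which forces $t_*=n$ and $q_n=q$. Then $|q_m|\le r_m$ for all $m\le n$. Comparing with the zero orbit in \eqref{cone}, we get $x_m\in U_m$.
\end{proof}

\begin{lem}\label{lem:disk}
There is a constant $\nu>0$ with the following property. In the setting of Lemma \ref{lem:orbit}, with $X_0$ late enough, let $n\ge0$ and $|w-w_n|<\sigma_n^{-\nu-4}$. Then there is a solution that starts at a bounce within $2\sigma_n^{-\nu}$ of $X_0$ and reaches a bounce $(w,\theta(w))\in\CO(\sigma_n,4)$ with the label of $X_n$. The function $\theta(w)$ is continuous.
\end{lem}

\begin{proof}
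On the ball of radius $\sigma_n^{-4}$ about $X_n$ use the coordinates
\[
q=G_n(w-w_n) ,\qquad z=(G_n^T)^{-1}(\theta-\theta_n) .
\]
The sign of $a-b$ is constant on this ball, and $G_{n+1}=G_nM_n$. So by \eqref{model}, $F$ takes the form required in Hypothesis \ref{hypo:T}, with
\[
S_n(q)=(G_{n+1}^T)^{-1}\big(\Lambda(w_n+G_n^{-1}q)-\Lambda(w_n)\big) .
\]
By Lemmas \ref{lem:step} and \ref{lem:orbit} we may take $L_n=\sigma_n^C$ and $\epsilon_n=\exp(-c\sigma_n^{2/3})$. Since $\sigma_n\ge\sigma_0+n$, we have $\lambda_n\le\lambda_{n+1}\le\sigma_n^C$ with a larger $C$.

Put $r_n:=\sigma_n^{-\nu}$, with $\nu$ so large that $U_n$ lies in the ball under consideration for every $n$. Then $r_{n+1}/r_n\le(1+1/\sigma_n)^{-\nu}$, so Hypothesis \ref{hypo:rates} holds when $\sigma_0$ is large. Apply Proposition \ref{prop:Wa} to $q=G_n(w-w_n)$, which satisfies $|q|<r_n$.
\end{proof}

\subsection{Head-on Bounces}

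A bounce with $a=b$ sends the solution towards a Taub point. We show that light then travels very far, provided that $y_j$ and $y_k$ are not too different.

\begin{lem}\label{lem:headon}
Fix $C_0$ and let $H$ be large. Suppose that a solution starts at a bounce in direction $i$ with
\[
H^{-C_0}\le a=b\le H^{C_0} ,\qquad y_j,y_k\ge H ,\qquad y_j+y_k\le\tfrac72H .
\]
Then $I_i\ge e^{H/20-2}$.
\end{lem}

\begin{proof}
Let $\omega:=a^2$, $\varepsilon:=e^{-19H/10}$, and $T:=e^{9H/5}$. With $X$ held fixed and $\varphi\ge0$, both $y_j$ and $y_k$ exceed their initial values by $\varphi-\log\cosh\varphi\in[0,\log2]$. So Lemma \ref{lem:flow}, with $N=Y=H$, carries the solution to $\varphi=6H$, at some time $\tau_1$. At that time
\begin{gather*}
\sigma,h_j,h_k\ge6H ,\qquad h_i\le\tfrac72H+2 ,\qquad s=(1+o(1))\,\omega ,\\
|v_j|+|v_k|\le H^Ce^{-H} ,\qquad V=O(e^{-2H}) .
\end{gather*}
The second identity in \eqref{id2} now improves the bound on $p_i$ to $p_i(\tau_1)\le H^Ce^{-2H}\le\varepsilon$.

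Let $[\tau_1,\tau_2]$ be the largest subinterval of $[\tau_1,\tau_1+T]$ on which $p_i\le2\varepsilon$. On it, \eqref{id2} gives
\[
V+\tfrac14(v_j-v_k)^2\le2\varepsilon s .
\]
Thus $s'\ge-2\varepsilon s$, and $s\ge\omega/2$ because $\varepsilon T=o(1)$. Lemma \ref{lem:basic} gives $s\le2\omega$ and $|p_i|\le2\varepsilon$. By \eqref{Vbounds}, $(v_j-v_k)^2\le16\varepsilon\omega+12e^{-4H}$. Therefore $|v_j|,|v_k|\le\omega/4$, so $p_j=s-v_j$ and $p_k=s-v_k$ are at least $\omega/4$. By \eqref{id1},
\[
p_i'\le2e^{-h_j}+2e^{-h_k}\le4e^{-6H-\omega(\tau-\tau_1)/4} .
\]
It follows that $p_i\le\varepsilon+16e^{-6H}/\omega<2\varepsilon$ on $[\tau_1,\tau_2]$, and hence $\tau_2=\tau_1+T$. On this interval $h_i\le\frac72H+2+2\varepsilon T\le\frac72H+4$. So $I_i\ge Te^{-7H/4-2}=e^{H/20-2}$.
\end{proof}

\subsection{The Density of Solutions with Large $I_i$}

It remains to find a head-on bounce in the future of the disk provided by Lemma \ref{lem:disk}.

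\begin{lem}\label{lem:aim}
Fix $i\in\{1,2,3\}$. For all large $n$, one of the solutions in Lemma \ref{lem:disk} has $I_i\ge\exp(c\sigma_n^{3/4})$.
\end{lem}

\begin{proof}
Put $N:=\sigma_n$, $\rho:=N^{-\nu-4}$, and $\one:=(1,1)^T$. A \emph{word} is a finite product of the matrices $M_\pm$. The length of a word is at most the sum of its entries, and the entries of a subword are at most those of the word.

\emph{Step 1: the choice of a word.} Let $K:=\lceil4/\rho\rceil$, and choose an integer vector $u$ with $|u/K-w_n|\le\rho/4$. Its components are positive. By the Euclidean algorithm, $u/K=t_1\Gamma_1\one$ for some $t_1>0$ and some word $\Gamma_1$ with entries at most $|u|$. Let $m:=\lceil4N/\rho\rceil$ and
\[
\Gamma:=\Gamma_1\,(M_+M_-^m)\,\Gamma_2\,M_+M_- .
\]
The letters $M_+$ and $M_-$ act on labels as two transpositions, which generate the symmetric group. So we can choose a word $\Gamma_2$ of length at most $3$ such that $\Gamma$, read from left to right, takes the label of $X_n$ to a label $(i,j,k)$ that begins with the given index $i$.

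The columns of $M_+M_-^m$ are $(m+1,m)^T$ and $\one$. Hence $\Gamma\one$ is a positive multiple of $\Gamma_1(1+\vartheta,1)^T$ for some $\vartheta\in[0,1/m]$. As $\Gamma_1$ is nonnegative, there is a $t>0$ with $|t\Gamma\one-u/K|\le|u/K|/m\le\rho/4$. We have $\|\Gamma\|\le N^C$, and therefore $t\ge N^{-C}$. The segment
\[
w(\xi):=t\,\Gamma\,(1+\xi,\,1-\xi)^T ,\qquad |\xi|\le\frac\rho{4N} ,
\]
lies in the disk $|w-w_n|<\rho$.

\emph{Step 2: the solutions follow the word.} Starting from $w(\xi)$, the model map removes the letters of $\Gamma$ one at a time and ends at $t(1+\xi,1-\xi)^T$. Before each of these steps, $a$, $b$, and $|a-b|$ lie in $[t/2,N]$.

We claim that the true solution through $(w(\xi),\theta(w(\xi)))$ makes the same steps, that it is in $\CO(N,C_1)$ before each of them for a fixed $C_1$, and that its $w$-coordinate differs negligibly from that of the model. This follows by induction from Lemma \ref{lem:step}. Indeed, the error in $w$ is a sum of at most $N^C$ negligible terms, each multiplied by the inverse of a subword, so it is negligible. Likewise $\theta$ is a sum of at most $N^C$ terms of size at most $N^C$, each multiplied by the transpose of a subword. This gives $|\theta|\le N^C$ with an exponent that does not depend on $C_1$, since the errors are at most $1$. The lower bounds on $\alpha/a$ and $\beta/b$ persist by \eqref{growth}. So $C_1$ can be fixed first, and the induction works for large $N$.

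\emph{Step 3: the last bounce.} The bounce reached at the end of the word has direction $i$ and depends continuously on $\xi$. At this bounce $a-b-2t\xi$ is negligible. So $a-b$ has opposite signs at the two ends of the segment, and we can fix $\xi$ with $a=b$. Note that $t/2\le a\le N$.

The last two letters are $M_+$ and $M_-$. By Lemma \ref{lem:step} they act on $\theta$, up to factors $1+o(1)$, as
\[
(\alpha,\beta)\mapsto(\alpha,\alpha+\beta)\mapsto(2\alpha+\beta,\alpha+\beta) .
\]
So at the last bounce $h_k/h_j=\alpha/\beta$ lies in $[1-o(1),2+o(1)]$. Also $h_j,h_k\ge N^{3/4}/2$ and $y_i=O(\log N)$. Thus $H:=\min(y_j,y_k)$ satisfies $H\ge N^{3/4}/3$ and $y_j+y_k\le(3+o(1))H$. Lemma \ref{lem:headon} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The function $I_i:\CP\to(0,\infty]$ is a supremum of continuous functions, namely the integrals over finite intervals. Hence $\{I_i>K\}$ is open for every $K$.

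Let $x\in\CP$ be the initial point of a regular solution, and fix a bounce $X_0$ of this solution as in Lemma \ref{lem:disk}. Letting $n\to\infty$ in Lemma \ref{lem:aim}, we find points converging to $X_0$ at which $I_i\to\infty$. Flow these points backward for the fixed time that separates $x$ from $X_0$. This only increases $I_i$, and it gives points converging to $x$. By Proposition \ref{prop:dense}, $\{I_i>K\}$ is dense. Baire's theorem applies to the intersection of these sets over $i=1,2,3$ and $K\in\mathbb N$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{Proof2}

Here $(n_1,n_2,n_3)=(1,-1,1)$. Put
\[
\psi:=y_1-y_2 ,\qquad \delta:=e^{-h_3/2} ,\qquad A:=A_3 ,\qquad p:=p_3 .
\]
Then $A_1=\delta e^{-\psi/2}$ and $A_2=-\delta e^{\psi/2}$, and we find
\begin{gather}
V=\big(A+2\delta\sinh\tfrac\psi2\big)^2+4\delta^2 ,\label{V8}\\
\psi''=-4\delta^2\sinh\psi-4A\delta\cosh\tfrac\psi2 .\label{psi}
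\end{gather}
Because of the last term, the set $\psi=\psi'=0$ is not invariant. We shall nevertheless find a solution that converges to it, by shooting backward inside a tube around this set.

Let $D:=d/d\sigma$, and write $\bA=A/s$, $\bd=\delta/s$, $\bp=p/s$, and $\bV=V/s^2$. The variables $(\bA,\bd,\bp,\psi,D\psi)$ satisfy a smooth autonomous system. By \eqref{id1} and \eqref{id2}, it includes the equations
\begin{equation}\label{norm}
\begin{gathered}
D\log\bA=\bp-1+\bV ,\qquad D\log\bd=\bV-\tfrac12\bp ,\\
D\bp=\bp\bV-2\bA^2-4\bA\bd\sinh\tfrac\psi2 ,\qquad \bp\big(1-\tfrac34\bp\big)=\bV+\tfrac14(D\psi)^2 .
\end{gathered}
\end{equation}
Since $V>0$, the function $s$ decreases and $0<\bp<\frac43$. Where $|\psi|\le1$, all five variables are uniformly bounded, by \eqref{V8} and \eqref{norm}. The product $\Delta:=\bA\bd^2=|\bA_1\bA_2\bA_3|$ satisfies
\begin{equation}\label{Delta}
D\log\Delta=-(1-3\bV)=-\big(1-\tfrac32\bp\big)^2-\tfrac34(D\psi)^2\in[-1,0] .
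\end{equation}

\subsection{Estimates inside the Tube}

\begin{lem}\label{lem:decay}
There are $\Delta_0,c,C>0$ such that, along any orbit segment on which $|\psi|\le1$ and $\Delta\le\Delta_0$, we have $\Delta(\sigma_2)\le Ce^{-c(\sigma_2-\sigma_1)}\Delta(\sigma_1)$ for $\sigma_1\le\sigma_2$.
\end{lem}

\begin{proof}
Let $\eta$ and $\Delta_0$ be small, and suppose that $1-3\bV\le\eta$ on a $\sigma$-interval of length one. There $\bV$ is close to $\frac13$, and $\bp$ is close to $\frac23$ by \eqref{Delta}. At each point either $\bA$ or $\bd$ is small. By \eqref{norm}, $D\bp$ is close to $\frac29$ in the first case and to $-\frac49$ in the second. So $|D\bp|\ge\frac15$ throughout the interval, and $\bp$ cannot stay close to $\frac23$.

Hence $1-3\bV>\eta$ somewhere in every interval of length one. Since $D\bV$ is bounded, the integral of $1-3\bV$ over such an interval has a positive lower bound. Now integrate \eqref{Delta}.
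\end{proof}

\begin{lem}\label{lem:tube}
There is a $C_1$ with the following property. If a segment as in Lemma \ref{lem:decay} ends at a point where $\psi=\psi'=0$, then $|\psi|+|D\psi|\le C_1\Delta^{1/2}$ on the whole segment.
\end{lem}

\begin{proof}
Let the segment end at $\tau=T$, and define
\[
\CJ(\tau):=\int_\tau^T4A\delta\cosh\tfrac\psi2\,d\tau ,\qquad
\CE:=\frac{(\psi'-\CJ)^2}{2\delta^2}+4(\cosh\psi-1) .
\]
We have $A\delta\,d\tau=s\bA\bd\,d\sigma$ and $\bA\bd\le C\Delta^{1/2}$. Since $s$ decreases, two applications of Lemma \ref{lem:decay} give
\[
0\le\CJ\le Cs\Delta^{1/2} ,\qquad \int_\tau^T\CJ\,d\tau\le C\Delta(\tau)^{1/2} .
\]
By \eqref{psi}, $(\psi'-\CJ)'=-4\delta^2\sinh\psi$. Also $(\delta^{-2})'=p\delta^{-2}>0$. Hence
\[
\CE'=\frac{p(\psi'-\CJ)^2}{2\delta^2}+4\CJ\sinh\psi\ge-C\CJ\,\CE^{1/2} .
\]
As $\CE(T)=0$, we obtain $\CE^{1/2}\le C\Delta^{1/2}$. Finally, $|\psi|\le\CE^{1/2}$ and $|D\psi|\le\bd\,(2\CE)^{1/2}+\CJ/s$.
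\end{proof}

\subsection{The Exceptional Solution}

Decrease $\Delta_0$ so that $C_1\Delta_0^{1/2}<1$. For large $n$ take a point with $\psi=D\psi=0$, $\bd=\frac14$, and $\Delta=1/n$. Here $\bV<\frac13$, so the constraint in \eqref{norm} can be solved for $\bp$. Follow the orbit of this point backward. By Lemma \ref{lem:tube} it cannot reach $|\psi|=1$ while $\Delta\le\Delta_0$. By Lemma \ref{lem:decay} it therefore reaches a point $x_n$ with $\Delta=\Delta_0$. By \eqref{Delta} this takes a $\sigma$-time of at least $\log(n\Delta_0)$.

The points $x_n$ lie in a compact set on which $\bA$ and $\bd$ are positive. Let $x$ be a limit point. By continuous dependence, its entire forward orbit satisfies $|\psi|+|D\psi|\le C_1\Delta^{1/2}$. By Lemma \ref{lem:decay}, $\Delta$, $\psi$, and $D\psi$ tend to zero. This proves the two limits stated in the theorem.

Since $|\bA_1\bA_2|=\bd^2$, we must show that $\bd$ does not tend to zero. Suppose that it does. Then $\bA^2=\bV+o(1)$, and \eqref{norm} gives
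\[
D\bp=-(2-\bp)\,\bp\,\big(1-\tfrac34\bp\big)+o(1) .
\]
So each level in $(0,\frac43)$ is eventually crossed only downward, and $\bp$ converges to $0$ or to $\frac43$. In both cases $\bV\to0$.

If $\bp\to\frac43$, then $D\log\bA\to\frac13$, which is impossible because $\bA$ is bounded. If $\bp\to0$, then $D\log\bA\to-1$ and $D\log\bd\to0$, so $\bA=o(\bd^4)$. Since $\bp\ge\bV\ge4\bd^2$, we get $D\bp\ge16\bd^4-C\bA>0$ at all late times. A positive increasing function cannot tend to zero. Thus $\limsup\bd>0$.

Finally, a Taub--NUT solution of this type has $A_1\equiv A_3$. For our solution this would give $\bd^3e^{-\psi/2}=\Delta\to0$, which we have just excluded. This completes the proof of Theorem \ref{thm2}.

\section{Applications}\label{App}

We translate Theorem \ref{thm1} into a statement about light cones. Let $\mathcal M$ be the spacetime \eqref{metric} over the maximal interval of existence, with the past in the direction of increasing $\tau$. Write $\mathrm I^-(x)$ for the chronological past of an event $x$.

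\begin{prop}
Suppose that $I_1=I_2=I_3=\infty$. Then for every event $x$ and every compact set $\mathcal K\subset\CG$ there is a $\tau_1$ such that $[\tau_1,\infty)\times\mathcal K\subset\mathrm I^-(x)$. In particular, any two events have a common past. In type IX, the chronological future of every past inextendible timelike curve is all of $\mathcal M$, so the past causal boundary is a single point.
\end{prop}

\begin{proof}
The group $\CG$ is connected, so it is generated by the one-parameter subgroups $\exp(te_i)$. Hence the spatial position of $x$ can be joined to any $g\in\CG$ by finitely many arcs of integral curves of the fields $\pm e_i$. Traverse these arcs one after another, with comoving speed $\frac12e^{-h_i/2}$ on an arc tangent to $e_i$. The resulting curve is timelike and past directed. Each arc is completed at a finite value of $\tau$, because the integrals \eqref{Ii} diverge. Thus $(\tau,g)\in\mathrm I^-(x)$ for some $\tau$.

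The set $\mathrm I^-(x)$ is open and is preserved when $\tau$ is increased, so the first assertion follows by compactness. In type IX we may take $\mathcal K=\CG=SU(2)$. Along a past inextendible timelike curve $\tau\to\infty$, so the curve enters $\mathrm I^-(x)$ for every $x$.
\end{proof}

By Theorem \ref{thm1} these conclusions hold on a dense $G_\delta$ set of vacuum data, while by \cite{Br} horizons form on a set of full measure. So neither the presence nor the absence of particle horizons is stable at any vacuum solution of type VIII or IX, even under homogeneous perturbations.

\appendix

\section{The Density of Regular Solutions}\label{appendix}

We prove Proposition \ref{prop:dense} by showing that almost every solution is regular. The idea of using phase volume to keep solutions away from the Taub points is due to Brehm \cite[Section 7]{Br}. We give a direct proof of the bounds in the form \eqref{regular} that we need.

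In the variables $(y,p)$ the system \eqref{sys} is Hamiltonian, with Hamiltonian $Q-V$. On the section $\CP_r:=\CP\cap\{\sigma=r\}$ the symplectic form induces the measure
\[
\mu=dy_1\,dy_2\,d(v_3-v_1)\,d(v_3-v_2) ,
\]
which is symmetric in the three indices. These four coordinates determine a point of $\CP_r$, because the constraint determines $s>0$. For $r<r'$ the flow maps $\CP_r$ injectively into $\CP_{r'}$ and preserves $\mu$. The Borel--Cantelli lemma therefore gives the following principle, in which $r$ runs over the powers of $2$:
\begin{itemize}
\item[$(*)$] If $Z_r\subset\CP_r$ are Borel sets with $\mu(Z_r)=O(r^{-c})$, then almost every solution meets only finitely many of them.
\end{itemize}
We write $B_i:=|A_i|$.

\smallskip
\emph{Step 1: almost every solution eventually has $s\ge\sigma^{-2}$.} We first show that $\{\sigma=r,\ V\le1\}$ has area $O(r^2)$. It suffices to treat $y_1\le y_2\le y_3$. Then $B_3\le1$, $B_2B_3\le1$, and
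\[
V\ge(B_1-B_2-B_3)^2-4B_2B_3 ,
\]
so $B_1-B_2\le4$. The part with $y_1\ge-3$ lies in a triangle of area $O(r^2)$. Where $y_1<-3$ we have $0\le y_2-y_1\le8e^{y_1}$, which contributes $O(1)$.

By the constraint,
\[
W=\tfrac16\sum_{i<j}(v_i-v_j)^2+\big(V+3e^{-2\sigma/3}\big) ,
\]
and both terms are nonnegative. Hence $Z_r=\{W\le r^{-3}\}$ has measure $O(r^{-1})$. By $(*)$ and the monotonicity of $W$, almost every solution eventually has $W\ge(2\sigma)^{-3}$, and so $s\ge\sigma^{-2}$. From now on we consider only such solutions. For them $d\tau\le\sigma^2d\sigma$ at late times.

\smallskip
\emph{Step 2: a bounded quantity.} By Lemma \ref{lem:basic} and Step 1, the negative part of $h_i'=p_i$ is integrable. So the $h_i$ are bounded below, and $\sum A_i^2\le\frac13s^2+2\sum e^{-h_i}$ is bounded. Choose an integer $K$ such that $u_i:=y_i+K\ge2$ for all $i$ and all $\tau\ge0$, and put $R:=\sum u_ip_i$. Then
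\[
R'=-2\sum_i(u_i-1)A_i^2+2\sum_{i<j}(u_i+u_j-2)A_iA_j .
\]
At a given time, number the indices so that $y_3$ is the largest. The terms containing $A_3$ are $O(\sigma e^{-\sigma/3})$. The sum of the others is at most
\[
-2(B_1-B_2)\big((u_1-1)B_1-(u_2-1)B_2\big) .
\]
This is nonpositive, since $e^{-u}$ and $(u-1)e^{-u}$ both decrease for $u\ge2$. So $R$ is bounded above. Thus for some integers $K$ and $K'$ the solution stays in the set
\[
\Omega:=\{u_1,u_2,u_3\ge2,\ R\le K',\ |v|\le K'\} .
\]
There are countably many pairs $(K,K')$, so we may fix one.

\smallskip
\emph{Step 3: the bound on $h_i$.} Let $Z_r$ be the part of $\Omega\cap\CP_r$ where $\min h_i\le r^{4/5}$. It suffices to treat $u_1\le u_2\le u_3$. Then $\zeta:=u_1+u_2\le2r^{4/5}$ for large $r$. Since $R\le K'$ and $p_i\ge-\sqrt6e^{-r/3}$, each $u_i|p_i|$ is bounded. So $|p_3|\le C/r$ and $|p_2|\le C/\zeta$. By \eqref{id2} and \eqref{Vbounds}, $v_1^2\le C/(r\zeta)$. Therefore
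\[
|v_2-v_1|=|p_3-2v_1|\le C(r\zeta)^{-1/2} ,\qquad |v_3-v_1|=|p_2-2v_1|\le C/\zeta ,
\]
and
\[
\mu(Z_r)\le C\int_0^{2r^{4/5}}r^{-1/2}\zeta^{-3/2}\,\zeta\,d\zeta=O(r^{-1/10}) .
\]
We apply $(*)$ at the last power of $2$ below $\sigma$, and use that the negative part of $h_i'$ is integrable. For almost every solution in $\Omega$ we eventually get $h_i\ge(\sigma/2)^{4/5}-1\ge\sigma^{3/4}$.

\smallskip
\emph{Step 4: the bound on $p_i$.} Let $Z_r$ be the part of $\Omega\cap\CP_r$ where $p_i\le r^{-5}$. For large $r$ we have $|p_i|\le r^{-5}$ there, so \eqref{id2} and \eqref{Vbounds} give $v_j^2,v_k^2\le Cr^{-5}$. Since $v$ is bounded and $y$ ranges over a triangle of area $O(r^2)$, we get $\mu(Z_r)=O(r^{-1/2})$. By \eqref{id1} and Step 3, $p_i'\le4\exp(-\sigma^{3/4})$ at late times. We apply $(*)$ at the first power of $2$ above $\sigma$. For almost every solution in $\Omega$ we eventually get
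\[
p_i\ge(2\sigma)^{-5}-4\int_\sigma^\infty r^2\exp(-r^{3/4})\,dr\ge\sigma^{-6} .
\]
So almost every solution is regular, and Proposition \ref{prop:dense} follows.

\end{document}
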